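\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\Ec}{\mathfrak{E}_c}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\newtheoremstyle{theorem}{11pt}{11pt}{}{}{\bfseries}{}{.5em}
     {\noindent\thmnumber{#2}. \thmname{#1}{\rm\thmnote{ (#3)}}}
\theoremstyle{theorem}

\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[thm]
\newtheorem{ques}[thm]{Question}

\begin{document}

\title[Homeomorphism groups and Erd\H{o}s space]{Homeomorphism groups that are stable complete Erd\H{o}s spaces}
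\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Menger manifold of positive dimension, or the Sierpi\'nski carpet of dimension $n \geq 1$, where $n \neq 3$. We prove that the homeomorphism group of $X$ is homeomorphic to the countably infinite power of complete Erd\H{o}s space. In particular, this determines the topological type of the homeomorphism groups of the Menger curve and of the planar carpet. These groups were shown to be different from complete Erd\H{o}s space itself by Dijkstra, van Mill and Stepr\=ans in 2004.
\end{abstract}


\maketitle

\section{Introduction}

Recall that the autohomeomorphisms of a compact metric space $X$ form a Polish group $\HH(X)$ in the topology of uniform convergence. A classical problem is to identify $\HH(X)$ as a topological space when $X$ is one of the basic spaces of topology. The answer is a Hilbert space manifold when $X$ is a surface \cite{luke-mason}, and also when $X$ is a Hilbert cube manifold, by a theorem of Ferry \cite{ferry} and Toru\'nczyk.

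The $n$-dimensional counterpart of the Hilbert cube is the universal Menger compactum $\mu^n$, and Bestvina \cite{bestvina} developed a theory of manifolds modeled on it. Their homeomorphism groups, like those of the Sierpi\'nski carpets, are very far from being manifolds. Brechner \cite{brechner} showed in 1966 that the groups of the Menger curve and of the planar carpet are totally disconnected. Oversteegen and Tymchatyn \cite{o-t} found a stronger property. A space is \emph{almost zero-dimensional} if each point has arbitrarily small neighborhoods which are intersections of clopen sets. We will need their result in the following form.

\begin{obs}
\label{obs:azd}
Let $X$ be a compact metric space of dimension $n \geq 1$ in which every non-empty open set contains a copy of the sphere $S^n$. Then $\HH(X)$ is almost zero-dimensional.
\end{obs}

\begin{proof}
Let $B$ be the closed $\varepsilon$-ball about $g_0 \in \HH(X)$ in the supremum metric, and let $h \notin B$. Near a point $x$ with $d(h(x),g_0(x)) > \varepsilon$ there is an $n$-sphere $\Sigma$ such that $h(\Sigma)$ misses the closed $\varepsilon$-neighborhood $N$ of $g_0(\Sigma)$. Since $\dim X \leq n$, some map $f \colon X \to S^n$ is constant on $N$ and is a homeomorphism on $h(\Sigma)$. The set of those $g$ for which $f \circ g$ is inessential on $\Sigma$ is clopen, contains $B$, and does not contain $h$.
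\end{proof}

Almost zero-dimensional spaces have dimension at most $1$ \cite{o-t}, and the best known one of dimension $1$ is \emph{complete Erd\H{o}s space} $\Ec$. Kawamura, Oversteegen and Tymchatyn \cite{k-o-t} identified several spaces with $\Ec$, among them the set of endpoints of the Lelek fan, and asked whether the groups above are further examples. Dijkstra \cite{dijkstra-menger}, repairing an argument of Brechner, found closed copies of $\Ec$ in these groups. However, Dijkstra, van Mill and Stepr\=ans \cite{d-vm-s} proved that $\Ec$ is not homeomorphic to its countable power $\Ec^\omega$, and deduced that it is not homeomorphic to the groups either.

This left the problem of whether the groups are homeomorphic to $\Ec^\omega$, which is called \emph{stable complete Erd\H{o}s space}. The closest results that we know of are Dijkstra's characterizations of $\Ec^\omega$ \cite{dijkstra-stable}, and the theorems of \cite{dijkstra-vm} and \cite{dijkstra-visser} which identify the (non-complete) subgroups preserving a suitable countable dense set with Erd\H{o}s space.

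In Corollary \ref{coro:main} we solve the problem affirmatively: $\HH(X)$ is homeomorphic to $\Ec^\omega$ whenever $X$ is a Menger manifold of positive dimension, or a Sierpi\'nski carpet of positive dimension other than $3$.

The proof has two parts. In Section \ref{sec:sequences} we show that, after taking countable powers and multiplying by the irrationals, a certain space of convergent sequences becomes homeomorphic to its subspace of monotone sequences. Our argument resembles the method by which Hern\'andez-Guti\'errez and Hoehn \cite{hg-h} construct endpoint rigid smooth fans. They prescribe a semi-continuous function by recursion over the tree of finite sequences, with summable tolerances, and then read off the topology of its graph. We carry out such a recursion for infinitely many functions at once. It is also related to the proof of the uniqueness of Lelek functions in \cite{dijkstra-vm}. In Section \ref{sec:flexible} we show that the space of convergent sequences splits off, up to a factor of the irrationals, from any almost zero-dimensional group whose members can slide an arc along itself with arbitrarily thin support. Section \ref{sec:groups} removes the extra factor and treats the examples.

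\section{Preliminaries}

Throughout, spaces are separable and metrizable, and $Y \approx Z$ means that $Y$ and $Z$ are homeomorphic. We write $\omega = \{0,1,2,\ldots\}$, so that $\omega^\omega$ is a copy of the irrationals. The set of finite sequences in $\omega$ is $\omega^{<\omega}$. For a sequence $s$, we write $s \restriction k$ for its first $k$ terms, and, if $s$ is finite, $s^\frown i$ for the result of appending $i$.

If $\langle X,d \rangle$ is compact, $\rho$ denotes the supremum metric on maps from $X$ to $X$. For $U \subseteq X$ open, $\HH_U(X)$ is the group of homeomorphisms which are the identity off $U$. If $U_0,U_1,\ldots$ are pairwise disjoint open sets with diameters tending to $0$, then any choice of $h_j \in \HH_{U_j}(X)$ can be \emph{combined} into one homeomorphism, equal to $h_j$ on $U_j$ and to the identity elsewhere. It depends continuously on the sequence $\langle h_j \rangle_{j \in \omega}$.

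\subsection{Almost zero-dimensional spaces}

Almost zero-dimensionality passes to subspaces and to countable products. We will use the following stability theorem.

\begin{thm}[Dijkstra \cite{dijkstra-stable}]
\label{thm:stable}
If $Y$ is a non-empty almost zero-dimensional Polish space, then $Y \times \Ec^\omega \approx \Ec^\omega$.
\end{thm}

Let $D_k = 2^{-k}\mathbb{Z}$. We give the following three sets the metric of the supremum norm, in which they are complete and separable:
\begin{align*}
\cc &= \{a \in \textstyle\prod_{k \in \omega} D_k \colon a \textrm{ converges in } \R\}, \\
\cc_0 &= \{a \in \cc \colon \lim a = 0\}, \textrm{ and} \\
\mm &= \{a \in \cc \colon 0 \leq a_0 \leq a_1 \leq \cdots\}.
\end{align*}
The first two are groups under addition. The norm takes only countably many values on $\cc_0$, so $\cc_0$ is zero-dimensional. By the Alexandrov--Urysohn characterization of the irrationals, $\cc_0^\omega \times \omega^\omega \approx \omega^\omega$.

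\begin{lemma}
\label{lemma:lift}
If $Y$ is almost zero-dimensional and $\alpha \colon Y \to \R$ is continuous, then there is a continuous $\sigma \colon Y \to \cc$ with $\lim \sigma(y) = \alpha(y)$ for all $y \in Y$.
\end{lemma}

\begin{proof}
By the Lindel\"of property there are non-empty sets $N_i$, $i \in \omega$, each the intersection of a decreasing sequence of clopen sets $N_{i,k}$, such that for every $\varepsilon > 0$ each point has a neighborhood $N_i$ with $\diam \alpha(N_i) < \varepsilon$. Let $L_i$ be the closed convex hull of $\alpha(N_i)$.

Given $y$ and $k$, let $S = \{i \leq k \colon y \in N_{i,k}\}$. Let $S'$ be the longest initial segment of $S$ for which $\bigcap_{i \in S'} L_i \neq \emptyset$, the empty intersection being $\R$. Choose $\sigma_k(y) \in D_k$ within $2^{-k}$ of this intersection, in a way that depends only on $k$ and $S$. Then $\sigma_k$ is locally constant.

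Fix $y_0 \in Y$ and $\varepsilon > 0$, and take a neighborhood $N_i$ of $y_0$ with $\diam L_i < \varepsilon$. Let $T = \{j < i \colon y_0 \notin N_j\}$, and choose $k_0 \geq i$ so large that
\[ W = N_i \smallsetminus \bigcup_{j \in T} N_{j,k_0} \]
is a neighborhood of $y_0$. If $y \in W$ and $k \geq k_0$, then $i \in S$, and $\alpha(y_0) \in L_j$ for every $j \in S$ with $j \leq i$. Hence $i \in S'$, and $|\sigma_k(y) - \alpha(y_0)| \leq \varepsilon + 2^{-k}$. This shows both that $\sigma_k(y_0) \to \alpha(y_0)$ and that $\sigma = \langle \sigma_k \rangle_{k \in \omega}$ is continuous at $y_0$.
\end{proof}

\subsection{USC functions}

Let $C$ be a Cantor set and let $\varphi \colon C \to [0,1]$ be upper semi-continuous (USC) and not identically zero. As in \cite{dijkstra-vm} and \cite{hg-h}, $G_0^\varphi$ denotes the part of the graph of $\varphi$ where $\varphi > 0$, and $L_0^\varphi = \{\langle t,y \rangle \colon 0 \leq y \leq \varphi(t)\}$. Suppose that $G_0^\varphi$ is dense in $L_0^\varphi \smallsetminus (C \times \{0\})$. Then $L_0^\varphi/(C \times \{0\})$ is a smooth fan whose set of endpoints $G_0^\varphi$ is dense. It is therefore the Lelek fan \cite{charatonik,bula-oversteegen}, and $G_0^\varphi \approx \Ec$ by \cite{k-o-t}.

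\begin{lemma}
\label{lemma:monotone}
$\mm \approx \Ec$.
\end{lemma}

\begin{proof}
Let $C$ be the product over $k \in \omega$ of the convergent sequences $\{t \in D_k \colon t \geq 0\} \cup \{\infty\}$. This is a Cantor set, and $\varphi(t) = 1/(1 + \sum_k t_k)$ is USC on it. Send $a \in \mm$ to $\langle t,\varphi(t) \rangle$, where $t_0 = a_0$ and $t_{k+1} = a_{k+1} - a_k$. By monotonicity, convergence in $\mm$ amounts to convergence of each coordinate and of the limits. So this map is a homeomorphism onto $G_0^\varphi$.

Now let $0 < y \leq \varphi(t)$. Increase the single coordinate $t_k$ by a non-negative element of $D_k$ within $2^{-k}$ of $1/y - 1/\varphi(t)$. As $k \to \infty$, the resulting points of $G_0^\varphi$ converge to $\langle t,y \rangle$.
\end{proof}

\section{Convergent sequences and monotone sequences}
\label{sec:sequences}

The goal of this section is the following.

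\begin{prop}
\label{prop:sequences}
$\cc^\omega \times \omega^\omega \approx \Ec^\omega \times \omega^\omega$.
\end{prop}

We first express the convergence of a sequence by the boundedness of countably many monotone quantities. For $x \in \R^\omega$, $m \geq 1$ and $k \in \omega$, let
\[ V_m^+(x,k) = \max \sum_{i=1}^r \left( x_{q_i} - x_{p_i} - \tfrac{1}{m} \right), \]
where the maximum is over all $r \geq 0$ and all $0 \leq p_1 < q_1 \leq p_2 < \cdots \leq p_r < q_r \leq k$. Let $V_m^-(x,k) = V_m^+(-x,k)$. These are the upward and downward versions of the truncated variation of \L{}ochowski \cite{lochowski}. We gather the upward ones into a single function:
\[ \psi(x,k) = V_1^+(x,k) + \sum_{m=1}^\infty 2^{-m} \frac{V_m^+(x,k)}{1 + V_m^+(x,k)} .\]
Put $\mathcal{F} = \{\psi\} \cup \{V_m^- \colon m \geq 1\}$.

If $F$ is any of the functions $V_m^\pm$ and $\psi$, then $F(x,k)$ depends only on $x_0,\ldots,x_k$ and is non-decreasing in $k$. Define
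\[ F^*(x,k) = \sup_{l \geq k} F(x,l) - F(x,k) \quad \textrm{and} \quad \osc(x,k) = \sup_{l \geq k} |x_l - x_k| .\]
We make four observations.
\begin{enumerate}[label=(\alph*)]
    \item \label{V lower} $\osc(x,k) \leq \frac{1}{m} + \max\{(V_m^+)^*(x,k), (V_m^-)^*(x,k)\}$.

    To see this, append the pair $k < l$ to a sum which realizes $V_m^\pm(x,k)$.

    \item \label{V upper} If $\osc(x,k) \leq \frac{1}{2m}$, then $(V_m^\pm)^*(x,k) \leq \osc(x,k)$.

    Indeed, the terms with $p_i \geq k$ are not positive. At most one term has $p_i < k < q_i$, and replacing $q_i$ by $k$ changes it by at most $\osc(x,k)$.

    \item \label{V still} If $x_{k+1} \geq x_k$ then $V_m^-(x,k+1) = V_m^-(x,k)$. Likewise, if $x_{k+1} \leq x_k$ then $V_m^+(x,k+1) = V_m^+(x,k)$.

    This holds because a sum with $q_r = k+1$ does not decrease when $q_r$ is replaced by $k$, or, in case $p_r = k$, when its last term is dropped.

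    \item \label{psi push} Fix $x_0,\ldots,x_k$. As a function of $x_{k+1} \in [x_k,\infty)$, the difference $\psi(x,k+1) - \psi(x,k)$ is $2$-Lipschitz and takes every value in $[0,\infty)$.

    Each $V_m^+(x,k+1)$ is $1$-Lipschitz in $x_{k+1}$. The difference vanishes at $x_k$ by \ref{V still}, and it is unbounded because $V_1^+(x,k+1)$ is.
\end{enumerate}

\begin{lemma}
\label{lemma:counters}
Let $x \in \R^\omega$.
\begin{enumerate}[label=(\roman*)]
    \item The sequence $x$ converges if and only if $\sup_k F(x,k) < \infty$ for every $F \in \mathcal{F}$.
    \item Suppose that $x$ converges, that $k_r \to \infty$, and that $x^{(r)} \in \R^\omega$ agrees with $x$ at all indices up to $k_r$. Then $x^{(r)} \to x$ uniformly if and only if $F^*(x^{(r)},k_r) \to 0$ for every $F \in \mathcal{F}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), necessity follows from \ref{V upper}. Conversely, the bounds on $\psi$ and $V_1^-$ make $x$ bounded. A bounded divergent sequence falls by more than $2/m$ infinitely many times, for some $m$, and then $V_m^-$ is unbounded.

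For (ii), notice that $x^{(r)} \to x$ uniformly if and only if $\osc(x^{(r)},k_r) \to 0$. By \ref{V lower} and \ref{V upper}, this holds if and only if $(V_m^\pm)^*(x^{(r)},k_r) \to 0$ for all $m$ and both signs. For each $m$ the numbers $V_m^+(x^{(r)},k_r) = V_m^+(x,k_r)$ are bounded, by \ref{V upper}. Hence the conditions on all the $V_m^+$ together are equivalent to $\psi^*(x^{(r)},k_r) \to 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sequences}]
Let $\mathcal{A}$ be the set of arrays $a = \langle a^j_k \rangle_{j,k \in \omega}$ such that $a^j_k \in D_k$, and $a^j_k = 0$ whenever $k \leq j$. Here $j$ indexes the rows $a^j$ and $k$ indexes the columns. Let $\mathcal{B} \subset \mathcal{A}$ consist of the arrays with non-decreasing rows. Let $\mathcal{A}_c$ and $\mathcal{B}_c$ be the respective sets of arrays all of whose rows converge, with the topology of uniform convergence on each row. Shifting and rescaling the rows shows that $\mathcal{A}_c \approx \cc^\omega$ and $\mathcal{B}_c \approx \mm^\omega$. So by Lemma \ref{lemma:monotone} it is enough to prove that $\mathcal{A}_c \times \omega^\omega \approx \mathcal{B}_c \times \omega^\omega$.

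Enumerate $\mathcal{F} \times \omega$ as $\{\langle F_j,i(j) \rangle \colon j \in \omega\}$. For each $s \in \omega^{<\omega}$ of length $k$ we will recursively define the columns $0,\ldots,k$ of an array $a \in \mathcal{A}$ and of an array $b \in \mathcal{B}$. For the empty sequence there is only the zero column.

Suppose that this has been done for $s$. There are countably many possible next columns $u$ for $a$, and countably many possible next columns $v$ for $b$; their free entries are those in the rows $j \leq k$. Given $u$ and $v$, let $\Delta$ denote the increment of a quantity from index $k$ to index $k+1$. Call the pair $\langle u,v \rangle$ \emph{matched} if at least one of the following holds:
\begin{enumerate}[label=(\Roman*)]
    \item \label{record} $|\Delta b^j - \Delta F_j(a^{i(j)})| \leq 2^{-k}$ for all $j \leq k$; or
    \item \label{push} $\Delta a^j \geq 0$ and $|\Delta b^j - \Delta \psi(a^j)| \leq 2^{-k}$ for all $j \leq k$.
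\end{enumerate}
Every $u$ belongs to a pair satisfying \ref{record}, obtained by rounding to $D_{k+1}$. By \ref{psi push}, every $v$ belongs to a pair satisfying \ref{push}. List the matched pairs as $\langle u_p,v_p \rangle$, $p \in \omega$, with each pair repeated infinitely often. To the sequence $s^\frown p$ we assign the new columns $u_p$ and $v_p$, and also the two numbers
\[ \xi(s^\frown p) = |\{q < p \colon u_q = u_p\}| \quad \textrm{and} \quad \zeta(s^\frown p) = |\{q < p \colon v_q = v_p\}| .\]
This finishes the recursion.

Each $f \in \omega^\omega$ now determines arrays $a_f \in \mathcal{A}$ and $b_f \in \mathcal{B}$, and sequences $\xi_f,\zeta_f \in \omega^\omega$. At every node $s$, the map $p \mapsto \langle u_p,\xi(s^\frown p) \rangle$ is a bijection onto the set of all pairs consisting of a possible next column and a natural number. Thus $f \mapsto \langle a_f,\xi_f \rangle$ is a bijection from $\omega^\omega$ onto $\mathcal{A} \times \omega^\omega$. Moreover, $f \restriction k$ determines, and is determined by, $\xi_f \restriction k$ together with the columns $0,\ldots,k$ of $a_f$. The same is true of $f \mapsto \langle b_f,\zeta_f \rangle$. We obtain a bijection
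\[ \Phi \colon \mathcal{A} \times \omega^\omega \to \mathcal{B} \times \omega^\omega, \qquad \Phi(a_f,\xi_f) = \langle b_f,\zeta_f \rangle .\]

\begin{claim}
\label{claim:tails}
Let $a = a_f$, $b = b_f$ and $k \geq \max\{j,i(j)\}$. Then
\begin{align*}
\osc(b^j,k) &\leq F_j^*(a^{i(j)},k) + \psi^*(a^j,k) + 2^{1-k}, \textrm{ and} \\
F_j^*(a^{i(j)},k) &\leq \osc(b^j,k) + \osc(b^{i(j)},k) + 2^{1-k}.
\end{align*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:tails}]
At the step from $l$ to $l+1$, where $l \geq k$, we have
\begin{align*}
\Delta b^j &\leq \Delta F_j(a^{i(j)}) + \Delta \psi(a^j) + 2^{-l}, \textrm{ and} \\
\Delta F_j(a^{i(j)}) &\leq \Delta b^j + \Delta b^{i(j)} + 2^{-l}.
\end{align*}
All of these increments are non-negative, so the first inequality is immediate, and so is the second in case \ref{record}. In case \ref{push}, either $F_j = \psi$ and we apply \ref{push} to the row $i(j)$, or else $F_j = V_m^-$ for some $m$ and the left side is $0$ by \ref{V still}. Now sum over $l \geq k$.
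\end{proof}

By the Claim and Lemma \ref{lemma:counters}(i), $a_f \in \mathcal{A}_c$ if and only if $b_f \in \mathcal{B}_c$. So $\Phi$ maps $\mathcal{A}_c \times \omega^\omega$ onto $\mathcal{B}_c \times \omega^\omega$.

To check continuity in both directions, let $f,f_0,f_1,\ldots$ be elements of $\omega^\omega$ whose arrays have convergent rows. Suppose that $\langle a_{f_r},\xi_{f_r} \rangle \to \langle a_f,\xi_f \rangle$, or that $\langle b_{f_r},\zeta_{f_r} \rangle \to \langle b_f,\zeta_f \rangle$. A column has finitely many free entries, and they lie in a discrete set. So in either case there are $k_r \to \infty$ with $f_r \restriction k_r = f \restriction k_r$. In particular, $\xi_{f_r} \to \xi_f$ and $\zeta_{f_r} \to \zeta_f$. By Lemma \ref{lemma:counters}(ii) and the Claim,
\begin{align*}
a_{f_r} \to a_f &\iff F_j^*(a_{f_r}^{i(j)},k_r) \to 0 \textrm{ for every } j \\
&\iff \osc(b_{f_r}^j,k_r) \to 0 \textrm{ for every } j \iff b_{f_r} \to b_f .
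\end{align*}
Therefore $\Phi$ restricts to the required homeomorphism.
\end{proof}

\section{Flexible arcs}
\label{sec:flexible}

In this section $\langle X,d \rangle$ is a compact metric space.

\begin{defi}
An arc $J \subseteq X$ will be called \emph{flexible} if for every subarc $I \subseteq J$ and every open set $U \supseteq I$ of $X$, each order preserving homeomorphism of $J$ which is the identity off $I$ extends to a member of $\HH_U(X)$.
\end{defi}

\begin{thm}
\label{thm:flexible}
Let $J$ be a flexible arc in $X$, let $O \supseteq J$ be open, and let $G$ be a closed subgroup of $\HH(X)$ containing $\HH_O(X)$. If $G$ is almost zero-dimensional, then $G \times \omega^\omega \approx \Ec^\omega$.
\end{thm}

Geoghegan \cite{geoghegan} and Keesling \cite{keesling} split factors off function spaces by combining reparametrizations of an arc with a canonical normalization of its image. We use the same idea, except that $G$ contains no flows. As a substitute we compose shears in thinner and thinner neighborhoods of the arc, a device which goes back to \cite{brechner} and \cite{dijkstra-menger}.

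For the next two results, fix a subarc $I$ of a flexible arc $J$, and a homeomorphism $\theta \colon [-\infty,\infty] \to I$. For $t \in \R$, let $\tau_t \colon J \to J$ be the identity off $I$, and let $\tau_t(\theta(r)) = \theta(r+t)$.

\begin{lemma}
\label{lemma:center}
There is a continuous $\alpha \colon \HH(X) \to \R$ such that $\alpha(g \circ h) = \alpha(g) + t$ whenever $h$ agrees with $\tau_t$ on $I$.
\end{lemma}

\begin{proof}
For $r \in \R$, let $w_g(r)$ be the distance from $g(\theta(r))$ to the pair of endpoints of $g(I)$. This is a positive continuous function which tends to $0$ at $\pm\infty$, and it depends continuously on $g$ in the supremum norm. So $\tilde{w}_g = \max\{0, w_g - \frac{1}{2}\max w_g\}$ is non-zero, and its support is bounded, locally uniformly in $g$. Let
\[ \alpha(g) = - \int r \, \tilde{w}_g(r) \, dr \Big/ \int \tilde{w}_g(r) \, dr .\]
If $h$ agrees with $\tau_t$ on $I$, then $\tilde{w}_{g \circ h}(r) = \tilde{w}_g(r+t)$, and the formula follows.
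\end{proof}

\begin{prop}
\label{prop:shear}
For every open $U \supseteq I$ there is a continuous map $\kappa \colon \cc \to \HH_U(X)$ such that $\kappa(a)$ extends $\tau_{\lim a}$ for all $a \in \cc$.
\end{prop}

\begin{proof}
We begin by bounding the size of an extension independently of its support.

\begin{claim}
\label{claim:modulus}
There is a function $\eta \colon \R \to [0,\infty)$ with $\eta(0) = 0$, continuous at $0$, such that for all $t$ and all open $N \supseteq I$, the map $\tau_t$ has an extension $v \in \HH_N(X)$ with $\rho(v,\id) \leq \eta(t)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:modulus}]
Some extension always exists, and the bound $\diam X$ always holds. So it is enough to show that, given $\varepsilon > 0$, the bound $\varepsilon$ can be achieved for all $N$ once $|t|$ is small.

Divide $I$ into finitely many arcs of diameter less than $\varepsilon/2$. Surround the interior division points by pairwise disjoint subarcs of $I$, also of diameter less than $\varepsilon/2$. If $|t|$ is small, there is an order preserving homeomorphism $f$ of $J$ which is the identity off these subarcs and agrees with $\tau_t$ near the division points. Then $f^{-1} \circ \tau_t$ is the identity near the interior division points. Thus each of $f$ and $f^{-1} \circ \tau_t$ is a finite composition of homeomorphisms supported in pairwise disjoint subarcs of $I$ of diameter less than $\varepsilon/2$. Extend these using pairwise disjoint open subsets of $N$ of diameter less than $\varepsilon/2$. The resulting extensions of $f$ and $f^{-1} \circ \tau_t$ each move points by less than $\varepsilon/2$, and we let $v$ be their composition.
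\end{proof}

For $a \in \cc$, let $t_0 = 0$ and $t_{k+1} = a_k$. We recursively choose $h_k \in \HH_U(X)$ and open sets $N_k$, both depending only on $a \restriction k$, with the following properties:
\begin{enumerate}[label=(\arabic*)]
    \item $h_0 = \id$, the map $h_k$ extends $\tau_{t_k}$, and $I \subseteq N_{k+1} \subseteq N_k \subseteq U$;
    \item $h_{k+1} = h_k \circ v_k$, where $v_k \in \HH_{N_k}(X)$ and $\rho(v_k,\id) \leq \eta(t_{k+1} - t_k)$; and
    \item \label{thin} For each $y \in N_k$ there is $z \in I$ with $d(y,z) \leq 2^{-k}$ and $d(h_k(y),h_k(z)) \leq 2^{-k}$.
\end{enumerate}
Given $h_k$, its uniform continuity provides $N_k$, and then Claim \ref{claim:modulus} provides $v_k$.

\begin{claim}
\label{claim:estimate}
Let $\delta_k = 2^{-k} + \sup_{i \geq k} \eta(t_{i+1} - t_i)$. If $l \geq k$ and $x \in N_k$, then there are $i \geq k$ and $z \in I$ such that $d(x,z) \leq \delta_k$ and $d(h_l(x),\tau_{t_i}(z)) \leq 2^{-k}$.
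\end{claim}

\begin{proof}[Proof of Claim \ref{claim:estimate}]
Let $i \leq l$ be the largest index with $x \in N_i$. Put $y = x$ if $i = l$, and $y = v_i(x)$ otherwise. The maps $v_j$ with $i < j < l$ fix $x$, so $h_l(x) = h_i(y)$. Since $y \in N_i$, we may apply \ref{thin}.
\end{proof}

Fix $a^* \in \cc$ and $\varepsilon > 0$. If $k$ is large and $a$ is close to $a^*$, then $a \restriction k = a^* \restriction k$, the number $\delta_k$ is as small as we wish, and all $t_i$ with $i \geq k$ are as close as we wish to $\lim a^*$. Now $h_l = h_k$ off $N_k$ for $l \geq k$. On $N_k$, apply Claim \ref{claim:estimate} to both $h_l$ and $h_k$, and use the uniform continuity of $\langle t,z \rangle \mapsto \tau_t(z)$ for bounded $t$. We find a number $k$, and a neighborhood of $a^*$ on which $h_k$ is independent of $a$ and $\rho(h_l,h_k) \leq \varepsilon$ for all $l \geq k$.

Consequently $\kappa(a) = \lim_l h_l$ exists uniformly and depends continuously on $a$. It is a continuous surjection which is the identity off $U$ and extends $\tau_{\lim a}$. On $X \smallsetminus N_k$ it agrees with $h_k$, so it is one-to-one there and takes no value in $I$. As $\bigcap_k N_k = I$, it follows that $\kappa(a)$ is one-to-one. Hence $\kappa(a) \in \HH_U(X)$.
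\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flexible}]
Choose subarcs $I_j \subset J$ and pairwise disjoint open sets $U_j$ with $I_j \subset U_j \subset O$ and $\diam U_j \to 0$. Apply Lemma \ref{lemma:center} and Proposition \ref{prop:shear} to each $I_j$, and combine the resulting homeomorphisms. This gives continuous maps $\alpha \colon G \to \R^\omega$ and $\kappa \colon \cc^\omega \to G$ such that
\[ \alpha(g \circ \kappa(a)) = \alpha(g) + \lim a ,\]
where the limit is taken in each coordinate. By Lemma \ref{lemma:lift} there is also a continuous $\sigma \colon G \to \cc^\omega$ with $\lim \sigma(g) = \alpha(g)$.

Let $G_0 = \{g \in G \colon \alpha(g) = 0\}$, and consider the space
\[ P = \{\langle g,a \rangle \in G \times \cc^\omega \colon \lim a = \alpha(g)\} .\]
The map $\langle g,a \rangle \mapsto \langle g, a - \sigma(g) \rangle$ is a homeomorphism from $P$ onto $G \times \cc_0^\omega$. The map $\langle g,a \rangle \mapsto \langle g \circ \kappa(a)^{-1}, a \rangle$ is a homeomorphism from $P$ onto $G_0 \times \cc^\omega$. In particular $G_0$ is non-empty, and being closed in $G$ it is Polish and almost zero-dimensional. Using Proposition \ref{prop:sequences} and Theorem \ref{thm:stable}, we conclude that
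\[ G \times \omega^\omega \approx G \times \cc_0^\omega \times \omega^\omega \approx G_0 \times \cc^\omega \times \omega^\omega \approx (G_0 \times \omega^\omega) \times \Ec^\omega \approx \Ec^\omega . \qedhere \]
\end{proof}

\section{Menger manifolds and Sierpi\'nski carpets}
\label{sec:groups}

It remains to remove the factor $\omega^\omega$ and to find flexible arcs. Say that an $n$-sphere $\Sigma$ contained in an open set $U \subseteq X$ is \emph{shrinkable in $U$} if the sets $h(\Sigma)$, for $h \in \HH_U(X)$, have arbitrarily small diameters.

\begin{thm}
\label{thm:main}
Let $X$ be a compact metric space of dimension $n \geq 1$ such that:
\begin{enumerate}[label=(\roman*)]
    \item \label{spheres} Every non-empty open set contains an $n$-sphere;
    \item \label{arc} $X$ contains a flexible arc $J$; and
    \item \label{shrink} Every open set $U$ which meets $J$ contains an $n$-sphere that is shrinkable in $U$.
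\end{enumerate}
If $G$ is a closed subgroup of $\HH(X)$ which contains $\HH_O(X)$ for some open $O \supseteq J$, then $G \approx \Ec^\omega$.
\end{thm}

\begin{proof}
By Observation \ref{obs:azd} and Theorem \ref{thm:flexible}, we only need to prove that $G \approx G \times \omega^\omega$.

Uniformly close maps into $S^n$ are homotopic. So the set of homotopy classes $[f]$ of maps $f \colon X \to S^n$ is countable, and we fix an enumeration of it. The group $G$ permutes this set by $[f] \cdot g = [f \circ g]$, and for each class $c$ the function $g \mapsto c \cdot g$ is locally constant.

Choose pairwise disjoint open sets $U_j \subset O$ which meet $J$, with $\diam U_j \to 0$, and $n$-spheres $\Sigma_j$ shrinkable in $U_j$. Since $\dim X \leq n$, there is $f_j \colon X \to S^n$ which is constant off $U_j$ and is a homeomorphism on $\Sigma_j$. Let
\[ Z_j = \{[f_j] \cdot h \colon h \in \HH_{U_j}(X)\} .\]
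The class $[f_j] \cdot h^{-1}$ is essential on $h(\Sigma_j)$, whereas any one class is inessential on all sufficiently small sets. Hence $Z_j$ is infinite. We give it the discrete topology.

For $g \in G$, let $c$ be the first class in the enumeration with $c \cdot g \in Z_j$, and put $\nu_j(g) = c \cdot g$. Then $\nu_j \colon G \to Z_j$ is locally constant. Suppose that $w$ is obtained by combining homeomorphisms $w_j \in \HH_{U_j}(X)$. Every class in $Z_j$ has a representative which is constant off $U_j$, so $w$ permutes $Z_j$ exactly as $w_j$ does. The same first class $c$ therefore serves for $g$ and for $g \circ w$, and
\[ \nu_j(g \circ w) = \nu_j(g) \cdot w_j .\]

For each $z \in Z_j$ fix $w_{j,z} \in \HH_{U_j}(X)$ with $[f_j] \cdot w_{j,z} = z$. For $\mathbf{z} = \langle z_j \rangle \in \prod_j Z_j$, let $w(\mathbf{z}) \in G$ combine the maps $w_{j,z_j}$. Write $\nu = \langle \nu_j \rangle$ and $G_1 = \{g \in G \colon \nu_j(g) = [f_j] \textrm{ for all } j\}$. Then $\langle g,\mathbf{z} \rangle \mapsto g \circ w(\mathbf{z})$ is a homeomorphism from $G_1 \times \prod_j Z_j$ onto $G$, with inverse $g \mapsto \langle g \circ w(\nu(g))^{-1}, \nu(g) \rangle$. Thus $G \approx G_1 \times \omega^\omega$, and so $G \approx G \times \omega^\omega$.
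\end{proof}

We now turn to the examples. A \emph{$\mu^n$-manifold} is a non-empty space locally homeomorphic to $\mu^n$. A closed subset is a \emph{$Z$-set} if the identity can be approximated arbitrarily closely by maps which avoid it. We need the following results of Bestvina \cite[Theorem 2.3.8, Section 3.1 and Chapter 6]{bestvina}; see also the survey \cite{c-k-t}. Let $M$ be a $\mu^n$-manifold.
\begin{enumerate}[label=(B\arabic*)]
    \item \label{B embed} Every compact space of dimension at most $n$ embeds in any given non-empty open subset of $M$ as a $Z$-set of $M$. If $A$ is a $Z$-set of $M$ and $U$ is open, then $A \cap U$ is a $Z$-set of $U$.
    \item \label{B unknot} For each open cover $\mathcal{U}$ of $M$ there is an open cover $\mathcal{V}$ such that every homeomorphism between $Z$-sets of $M$ which is $\mathcal{V}$-close to the inclusion extends to a homeomorphism of $M$ which is $\mathcal{U}$-close to the identity.
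\end{enumerate}

\begin{prop}
\label{prop:menger}
Let $M$ be a $\mu^n$-manifold, $n \geq 1$. Let $X$ be $M$ if $M$ is compact, and the one point compactification of $M$ otherwise. Then $X$ satisfies \ref{spheres}, \ref{arc} and \ref{shrink} of Theorem \ref{thm:main}, with $J \subset M$.
\end{prop}

\begin{proof}
We have $\dim X = n$, and \ref{spheres} follows from \ref{B embed}. Let $J$ be an arc which is a $Z$-set of $M$.

It is enough to consider non-empty open sets $U \subseteq M$ with $U \neq X$. Such a $U$ is a $\mu^n$-manifold. Let $\mathcal{U}$ be its cover by the open balls with center $x \in U$ and radius $\frac{1}{3} d(x,X \smallsetminus U)$. A homeomorphism of $U$ which is $\mathcal{U}$-close to the identity extends to a member of $\HH_U(X)$. Let $\mathcal{V}$ be the cover of $U$ given by \ref{B unknot}.

For \ref{arc}, let $I \subset U$ be a subarc of $J$, and let $f$ be an order preserving homeomorphism of $J$ which is the identity off $I$. Then $f$ is isotopic to the identity through maps of the same kind. Since $I$ is compact, $f$ is a finite composition of such maps, each $\mathcal{V}$-close to the identity on $J \cap U$. Each of them extends to a member of $\HH_U(X)$ by \ref{B unknot}.

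For \ref{shrink}, fix a non-empty $V \in \mathcal{V}$. By \ref{B embed}, $V$ contains arbitrarily small $n$-spheres which are $Z$-sets of $U$. By \ref{B unknot}, any one of them is carried to any other by a member of $\HH_U(X)$.
\end{proof}

The \emph{Sierpi\'nski carpet of dimension $n$} is obtained from $[0,1]^{n+1}$ by dividing it into $3^{n+1}$ congruent cubes, deleting the interior of the central one, and repeating this in each of the retained cubes. We call the deleted open cubes \emph{holes}.

More generally, call a compact nowhere dense set $A \subset S^{n+1}$ a \emph{Sierpi\'nski set} if the components $W$ of its complement have pairwise disjoint closures and diameters tending to $0$, and each $S^{n+1} \smallsetminus W$ is an $(n+1)$-cell. The following is due to Whyburn \cite{whyburn} for $n = 1$ and to Cannon \cite{cannon} in general; see also \cite{dijkstra-visser} for this formulation.
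\begin{enumerate}[label=(W)]
    \item \label{WC} Let $n \neq 3$. If $W$ and $W'$ are complementary components of Sierpi\'nski sets $A$ and $A'$ in $S^{n+1}$, then each homeomorphism $\partial W \to \partial W'$ extends to a homeomorphism $A \to A'$.
\end{enumerate}

\begin{prop}
\label{prop:carpet}
The Sierpi\'nski carpet $X$ of dimension $n \geq 1$, $n \neq 3$, satisfies \ref{spheres}, \ref{arc} and \ref{shrink} of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
The boundaries of the holes give \ref{spheres}. Suppose that $B \subseteq [0,1]^{n+1}$ is the image of a cube under a homeomorphism of $\R^{n+1}$, and that $\partial B$ misses the closure of every hole which meets $B$. Then $X \cap B$ is a Sierpi\'nski set, and $\partial B$ bounds one of its complementary components. We call such a cell $B$ \emph{good}.

Write points as $\langle x,y \rangle \in [0,1] \times [0,1]^n$, and let $J = [\frac{1}{3},\frac{2}{3}] \times \{0\}$. Every cube of the $k$-th subdivision which meets $[0,1] \times \{0\}$ is retained.

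For \ref{arc}, let $I$, $U$ and $f$ be given, and regard $f$ as a homeomorphism of $[0,1]$ which is the identity off $I$. Choose $k$ and $p,q \in 3^{-k}\mathbb{Z} \cap [0,1]$ so that $I \subset (p,q) \times \{0\}$ and the box $B = [p,q] \times [0,3^{-k}]^n$ satisfies $X \cap B \subset U$. This box is a row of retained cubes, so it is good. Let $\lambda(y) = 1 - 3^k \max_i y_i$. The map
\[ \langle x,y \rangle \mapsto \langle \lambda(y) f(x) + (1 - \lambda(y)) x, \, y \rangle \]
is a homeomorphism of $B$ which is the identity on the faces $x = p$, $x = q$ and $y_i = 3^{-k}$. By \ref{WC}, its restriction to $\partial B$ extends to a homeomorphism of $X \cap B$. Extending further by the identity gives the required member of $\HH_U(X)$.

For \ref{shrink}, choose a retained cube $Q$ which meets $J$ and has $X \cap Q \subset U$, and use rescaled coordinates in which $Q = [0,1]^{n+1}$. Consider the boxes $B = [c,c'] \times [0,c']^n$, where $c < c'$ are points of the middle thirds Cantor set which are not triadic rationals. A hyperplane on which one coordinate equals $0$, $c$, $c'$ or $1$ misses the closure of every hole in $Q$. So both $B$ and the notched cube $\overline{Q \smallsetminus B}$ are good.

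Given two such boxes $B$ and $B'$, take a homeomorphism of $Q$ which carries $B$ onto $B'$ and is the identity on the faces $x = 0$, $x = 1$ and $y_i = 1$. Restrict it to $\partial Q \cup \partial B$, and apply \ref{WC} once to the boxes and once to the notched cubes. Extending by the identity, we get a member of $\HH_U(X)$ which carries $X \cap B$ onto $X \cap B'$. Since $B'$ may be arbitrarily small, the boundary of any hole in $B$ is shrinkable in $U$.
\end{proof}

For a non-compact Menger manifold $M$, we give $\HH(M)$ the compact-open topology. Since $M$ is locally compact and locally connected, this group is the stabilizer of the point at infinity in the homeomorphism group of the one point compactification \cite{arens}. So Theorem \ref{thm:main} applies with $O = M$, and we have proved the following.

\begin{coro}
\label{coro:main}
Let $n \geq 1$. The group $\HH(X)$ is homeomorphic to $\Ec^\omega$ whenever:
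\begin{enumerate}[label=(\roman*)]
    \item $X$ is a $\mu^n$-manifold, compact or not; or
    \item $X$ is the Sierpi\'nski carpet of dimension $n$, and $n \neq 3$.
\end{enumerate}
In particular, all of these groups are homeomorphic to each other.
\end{coro}

The restriction $n \neq 3$ enters only through the quoted statement \ref{WC}. Our argument does not cover the remaining Menger compacta, because we do not know whether they contain flexible arcs. We close with two questions.

\begin{ques}
Let $X$ be the $n$-dimensional Menger compactum in $\R^m$, where $n + 1 < m < 2n + 1$. Is $\HH(X)$ homeomorphic to $\Ec^\omega$?
\end{ques}

\begin{ques}
Let $G$ be an almost zero-dimensional Polish group which contains a closed copy of $\Ec^\omega$. Is $G$ homeomorphic to $\Ec^\omega$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{arens} R. Arens, \emph{Topologies for homeomorphism groups}, Amer. J. Math. \textbf{68} (1946), 593--610.

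\bibitem{bestvina} M. Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta}, Mem. Amer. Math. Soc. \textbf{71} (1988), no.~380.

\bibitem{brechner} B. L. Brechner, \emph{On the dimensions of certain spaces of homeomorphisms}, Trans. Amer. Math. Soc. \textbf{121} (1966), 516--548.

\bibitem{bula-oversteegen} W. D. Bula and L. G. Oversteegen, \emph{A characterization of smooth Cantor bouquets}, Proc. Amer. Math. Soc. \textbf{108} (1990), 529--534.

\bibitem{cannon} J. W. Cannon, \emph{A positional characterization of the $(n-1)$-dimensional Sierpi\'nski curve in $S^n$ $(n \neq 4)$}, Fund. Math. \textbf{79} (1973), 107--112.

\bibitem{charatonik} W. J. Charatonik, \emph{The Lelek fan is unique}, Houston J. Math. \textbf{15} (1989), 27--34.

\bibitem{c-k-t} A. Chigogidze, K. Kawamura, and E. D. Tymchatyn, \emph{Menger manifolds}, Continua (Cincinnati, OH, 1994), Lecture Notes in Pure and Appl. Math., vol.~170, Dekker, 1995, pp.~37--88.

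\bibitem{dijkstra-menger} J. J. Dijkstra, \emph{On homeomorphism groups of Menger continua}, Trans. Amer. Math. Soc. \textbf{357} (2005), 2665--2679.

\bibitem{dijkstra-stable} J. J. Dijkstra, \emph{Characterizing stable complete Erd\H{o}s space}, Israel J. Math. \textbf{186} (2011), 477--507.

\bibitem{dijkstra-vm} J. J. Dijkstra and J. van Mill, \emph{Erd\H{o}s space and homeomorphism groups of manifolds}, Mem. Amer. Math. Soc. \textbf{208} (2010), no.~979.

\bibitem{d-vm-s} J. J. Dijkstra, J. van Mill, and J. Stepr\=ans, \emph{Complete Erd\H{o}s space is unstable}, Math. Proc. Cambridge Philos. Soc. \textbf{137} (2004), 465--473.

\bibitem{dijkstra-visser} J. J. Dijkstra and D. Visser, \emph{Homeomorphism groups of Sierpi\'nski carpets and Erd\H{o}s space}, Fund. Math. \textbf{207} (2010), 1--19.

\bibitem{ferry} S. Ferry, \emph{The homeomorphism group of a compact Hilbert cube manifold is an ANR}, Ann. of Math. (2) \textbf{106} (1977), 101--119.

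\bibitem{geoghegan} R. Geoghegan, \emph{On spaces of homeomorphisms, embeddings, and functions I}, Topology \textbf{11} (1972), 159--177.

\bibitem{hg-h} R. Hern\'andez-Guti\'errez and L. C. Hoehn, \emph{Smooth fans that are endpoint rigid}, arXiv:2206.12776.

\bibitem{k-o-t} K. Kawamura, L. G. Oversteegen, and E. D. Tymchatyn, \emph{On homogeneous totally disconnected $1$-dimensional spaces}, Fund. Math. \textbf{150} (1996), 97--112.

\bibitem{keesling} J. Keesling, \emph{Using flows to construct Hilbert space factors of function spaces}, Trans. Amer. Math. Soc. \textbf{161} (1971), 1--24.

\bibitem{lochowski} R. \L{}ochowski, \emph{On truncated variation of Brownian motion with drift}, Bull. Pol. Acad. Sci. Math. \textbf{56} (2008), 267--281.

\bibitem{luke-mason} R. Luke and W. K. Mason, \emph{The space of homeomorphisms on a compact two-manifold is an absolute neighborhood retract}, Trans. Amer. Math. Soc. \textbf{164} (1972), 275--285.

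\bibitem{o-t} L. G. Oversteegen and E. D. Tymchatyn, \emph{On the dimension of certain totally disconnected spaces}, Proc. Amer. Math. Soc. \textbf{122} (1994), 885--891.

\bibitem{whyburn} G. T. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. \textbf{45} (1958), 320--324.

\end{thebibliography}

\end{document}
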